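\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}\def\AA{\mathbb{A}}\def\PP{\mathbb{P}}\def\LL{\mathbb{L}}
\def\kk{\Bbbk}\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}\def\cZ{\mathcal{Z}}\def\fm{\mathfrak{m}}\def\fM{\mathfrak{M}}
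\def\Ainf{A_{\mathrm{inf}}}\def\St{\mathrm{St}}\def\wY{\widetilde{Y}}

\begin{document}

\title{Hodge level and irrationality of motivic zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety. We prove that if the Kapranov motivic zeta function $Z(X,t)$ is pointwise rational, then $h^{a,b}(X)=0$ whenever $|a-b|\ge 2$. This range of bidegrees is optimal, and it suffices to assume rationality after inverting the Lefschetz class. The result extends Shein's obstruction from holomorphic forms of even degree to the whole Hodge diamond. The main case is cohomology of odd degree, for which we construct a motivic measure using Steenrod operations, integral $p$-adic Hodge theory and invariant theory. As an application, we decide the rationality of $Z(X,t)$ for all smooth hypersurfaces other than cubic threefolds, quartic threefolds and cubic fivefolds.
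\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are reduced quasi-projective schemes over $\CC$. We write $K_0(\cV_\CC)$ for their Grothendieck ring and $\LL$ for the class of $\AA^1$. A \emph{motivic measure} is a ring homomorphism $\mu$ out of $K_0(\cV_\CC)$. The \emph{Kapranov zeta function} of a variety $X$ is
\[
Z(X,t)=\sum_{n\ge0}[\Sym^n X]\,t^n,
\]
and $Z_\mu(X,t)$ is its image under $\mu$. As in \cite{LL2}, we call $Z(X,t)$ \emph{pointwise rational} if $Z_\mu(X,t)$ is a rational function for every measure $\mu$ with values in a field. A series that is rational over $K_0(\cV_\CC)$ is pointwise rational.

Kapranov proved rationality for curves and asked about higher dimensions \cite{Ka}. Larsen and Lunts showed that for a smooth projective surface it holds exactly when the Kodaira dimension is negative \cite{LL1,LL2}. In arbitrary dimension, Shein proved the following (see also \cite{Bu} for a graded variant).

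\begin{theorem}[{\cite[Theorem 1.2]{Sh}}]\label{shein}
Let $X$ be a smooth connected projective variety of dimension greater than one. If {\rm(a)} $\kappa(X)\ge0$, or {\rm(b)} $h^{2i,0}(X)\ne0$ for some $i>0$, then $Z(X,t)$ is not pointwise rational.
\end{theorem}

Ershov has since used unramified cohomology to give rationally connected examples, including Fano varieties \cite{Er}. The measures of \cite{LL1,LL2,Sh,Er} all vanish on $\LL$. Larsen and Lunts found a K3 surface over $\QQ$ whose zeta function stays irrational when $\LL$ is inverted \cite{LL3}, and Shein suggested that rationality over $K_0(\cV_\CC)[\LL^{-1}]$ should be a strong geometric restriction.

The \emph{Hodge level} $\ell(X)$ of a smooth projective variety is the largest value of $|a-b|$ such that $h^{a,b}(X)\ne0$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a smooth connected complex projective variety with $\ell(X)\ge2$. Then there is a motivic measure $\mu$ with values in a field of characteristic zero such that $\mu(\LL)$ is transcendental over $\QQ$ and $Z_\mu(X,t)$ is not rational. In particular, $Z(X,t)$ is not pointwise rational, and it is not rational over $K_0(\cV_\CC)[\LL^{-1}]$.
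\end{theorem}

Thus the bidegrees $(2i,0)$ in Theorem \ref{shein}(b) can be replaced by all $(a,b)$ with $|a-b|\ge2$, of either parity. No further bidegree can be added. Indeed, if $C$ is a curve of positive genus, then $C\times\PP^{d-1}$ has $h^{a,b}\neq0$ for all $0\le a,b\le d$ with $|a-b|\le1$, and its zeta function $\prod_{j<d}Z(C,\LL^jt)$ is rational. The theorem applies, for instance, to every smooth cubic sevenfold and every smooth quartic fivefold, although these are Fano varieties whose even cohomology is spanned by algebraic classes. It is not a full rationality criterion and it does not contain Theorem \ref{shein}(a), since an Enriques surface has level $0$.

The substance of the paper is the case where $\ell(X)$ is odd. Classes of odd degree anticommute, so they contribute only a polynomial factor to the zeta function of rational cohomology. Modulo a prime $p$, however, a class $x\in H^{2i+1}(X)$ produces a class
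\[
c_k=P^{ip^{k-1}}\cdots P^{ip}P^i\,\iota(x)\in H^{2ip^k+1}(\Sym^{p^k}X)
\]
for every $k$, as in Nakaoka's description of symmetric powers of spheres \cite{Na}. We show that $c_k$ survives on a smooth projective variety mapping to $\Sym^{p^k}X$ (Proposition \ref{nonzero}). If $\ell(X)\ge3$, then for suitable $p$ and $x$ the products of these classes vanish on all smooth projective varieties of small dimension (Proposition \ref{vanishing}). Invariant theory converts this into a multiplicative filtration on the mod $p$ cohomology of \emph{all} smooth projective varieties, and hence into a motivic measure (Proposition \ref{filtration}). For this measure the zeta function is an infinite product indexed by the powers of $p$. The class $c_k$ makes the $k$-th factor nontrivial, which rules out rationality.

The case of even level is more elementary, and we include it to make the statement complete. It uses the same product formula, with a measure built from integral Hodge structures.

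The idea of exploiting the behaviour of $\Sym^p$ modulo $p$ comes from \cite{LL3}. The passage from symmetric to cyclic powers follows Voevodsky \cite{V2}. Bloch--Esnault \cite{BE} and Farb--Kisin--Wolfson \cite{FKW} used $p$-adic Hodge theory to restrict the supports of mod $p$ classes, and Proposition \ref{vanishing} is in the same spirit. Integral Hodge structures were used as invariants of classes in $K_0(\cV_\CC)[\LL^{-1}]$ in \cite{Ef}.

Section \ref{sec:cyc} studies resolutions of cyclic powers and Section \ref{sec:weight} proves the product formula. Theorem \ref{main} is proved in Section \ref{sec:main}, and Section \ref{sec:app} contains applications.

\section{Singularities of cyclic powers}\label{sec:cyc}

Let $p$ be an odd prime and $G=\ZZ/p$. In this section cohomology has coefficients in $\FF_p$ unless indicated otherwise. We write $P^j$ for the Steenrod powers and $\beta$ for the Bockstein, and $H^*(BG)=\FF_p[\tau]\otimes\Lambda(s)$ with $\tau=\beta s$. For a finite complex or a projective variety $Y$ put $\Cyc Y=Y^p/G$, and identify the diagonal with $Y$.

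We recall the description of $H^*_G(Y^p)$ from \cite[Chapters VII, VIII]{SE}. A class $z\in H^m(Y)$ has an external power $P(z)\in H_G^{pm}(Y^p)$ lifting $z^{\otimes p}$. It is defined for any commutative coefficient ring and is additive modulo transfers from $H^*(Y^p)$. The group $H_G^*(Y^p)$ is spanned by transfers and by products of the $P(z)$ with elements of $H^*(BG)$. Transfers are killed by $s$ and by restriction to $Y\times BG$. The restriction of $P(z)$ is a unit multiple of $z\otimes\tau^{(p-1)m/2}$, plus terms of higher degree in $Y$. This has two consequences.
\begin{itemize}
\item[(S1)] The kernel of $H^*_G(Y^p)\to H^*(Y\times BG)$ is killed by $s$.
\item[(S2)] If a homogeneous class in the image of this map has its lowest nonzero K\"unneth component in $H^m(Y)\otimes H^*(BG)$, then its degree is at least $pm$.
\end{itemize}

\begin{notation}\label{not}
Let $Y$ be a smooth connected projective variety of positive dimension. We denote by $\rho:\wY\to\Cyc Y$ the functorial resolution \cite[Theorem 3.36]{Ko}. It is an isomorphism over $U=\Cyc Y\setminus Y$, and we put $E=\rho^{-1}(Y)$. By a stratification we mean the successive differences of a finite filtration by closed subsets.
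\end{notation}

\begin{lemma}\label{exceptional}
\begin{itemize}
\item[(a)] $H^*(E,\ZZ)$ is a free $H^*(Y,\ZZ)$-module with a basis consisting of restrictions of algebraic classes on $\wY$.
\item[(b)] $\Sym^nE$ is stratified by varieties $W\times\AA^j$ with $\dim W\le n\dim Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y^\circ\to\AA^e$ be an \'etale chart on an open subset of $Y$. The induced map from $\Cyc Y^\circ$ to $\Cyc\AA^e=\AA^e\times Q$, where $Q=\AA^{(p-1)e}/G$, is \'etale near the diagonal. The resolution commutes with smooth morphisms, so $E|_{Y^\circ}=Y^\circ\times F$, where $F$ is the fiber of the resolution $Q'\to Q$ over the vertex.

The variety $Q$ is toric, and the torus action lifts to $Q'$ by functoriality. Take a general cocharacter contracting $Q$ to its vertex. Its attracting Bia\l ynicki-Birula cells stratify $Q'$, and its repelling cells stratify $F$. Hence $H^*(F,\ZZ)=H^*(Q',\ZZ)$ is free on classes of algebraic cycles on $Q'$. Pull these cycles back to an open subset of $\wY$ and take closures. The Leray--Hirsch theorem then gives (a).

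We also see that $E$ is stratified by products of subvarieties of $Y$ with affine spaces. Part (b) follows, because $\Sym^n(W\times\AA^1)\to\Sym^nW$ is a piecewise trivial fibration with fiber $\AA^n$ \cite[Lemma 4.4 and its proof]{Go}.
\end{proof}

Part (b) of the next lemma is an analogue of Totaro's theorem on the Hilbert scheme of two points \cite{To}.

\begin{lemma}\label{torsionfree}
Assume that $H^*(Y,\ZZ)$ has no $p$-torsion.
\begin{itemize}
\item[(a)] The restriction to $U$ of any class in $H^*_G(Y^p,\ZZ_{(p)})$ extends to $\wY$.
\item[(b)] $H^*(\wY,\ZZ)$ has no $p$-torsion.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N$ be a closed invariant tubular neighborhood of the diagonal in $Y^p$. Let $\widetilde N=\rho^{-1}(N/G)$, a compact oriented manifold with boundary $S=\partial N/G$.

(a) The ring $H^*_G(N,\ZZ_{(p)})$ is generated by $H^*(Y,\ZZ_{(p)})$ and the integral lift of $\tau$. Classes from $Y$ extend from $S$ to $\widetilde N$ through the projection $\widetilde N\to Y$. On $U$ the lift of $\tau$ is the Chern class of an algebraic line bundle, so it extends to $\wY$. Now apply Mayer--Vietoris.

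(b) We show that every $z\in H^*(\wY)$ lifts to $\ZZ_{(p)}$. Put $B=H^*(Y)[\tau]$. The equivariant Euler class $\epsilon\in B$ of the diagonal is a polynomial in $\tau$ whose leading coefficient is a unit. Hence the Gysin map $j_*$ of the diagonal is injective, $H^*_G(Y^p)\to H^*(U)$ is surjective, and
\[
H^*(S)=B/\epsilon\oplus s\,(B/\epsilon).
\]
The image of $H^*(\widetilde N)$ in $H^*(S)$ is isotropic for the Poincar\'e pairing. It contains $B/\epsilon$ by the proof of (a), so it equals $B/\epsilon$ by a dimension count.

Write $z|_U=(b_0+sb_1)|_U$, where $b_0,b_1\in H^*_G(Y^p)$ lift to $\ZZ_{(p)}$. Their restrictions to the diagonal lie in $B$. Since $z|_S\in B/\epsilon$, the restriction of $b_1$ is $\epsilon b'$ for some $b'\in B$. By (S1) we have $s(b_1-j_*b')=0$, and so $z|_U=b_0|_U$. By (a), $z$ differs from a liftable class by a class coming from $H_*(E)$. The latter lifts by Lemma \ref{exceptional}(a).
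\end{proof}

The finite map $\pi:Y\times\Sym^{n-1}Y\to\Sym^nY$ has a trace $\pi_*\FF_p\to\FF_p$, which sums over the points of a zero-cycle with their multiplicities. For $y\in H^*(Y)$ let $\iota(y)\in H^*(\Sym^nY)$ be the trace of $\mathrm{pr}_1^*y$. This construction works with any coefficients. It is natural in $Y$ and additive with respect to addition of zero-cycles, and the pullback of $\iota(y)$ from $\Sym^{mn}Y$ to $\Sym^m\Sym^nY$ is $\iota(\iota(y))$. We also write $\iota(y)$ for the pullback from $\Sym^pY$ to $\Cyc Y$.

For a smooth connected projective $X$ of positive dimension, set $Y_0=X$ and $Y_{k+1}=\widetilde{Y_k}$. There are natural morphisms
\[
f_k:Y_k\longrightarrow\Sym^{p^k}X .
\]
The degree of $f_k$ is prime to $p$, as $Y_k$ is birational to the quotient of $X^{p^k}$ by a Sylow $p$-subgroup of $S_{p^k}$.

\begin{proposition}\label{nonzero}
Assume that $H^*(X,\ZZ)$ has no $p$-torsion. Let $i\ge1$ and $\Theta_k=P^{ip^{k-1}}\cdots P^{ip}P^i$. Then the map
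\[
H^{2i+1}(X)\longrightarrow H^{2ip^k+1}(Y_k),\qquad x\longmapsto f_k^*\Theta_k\iota(x),
\]
is injective for every $k\ge0$.
\end{proposition}

\begin{proof}
The map from the Borel construction to $\Cyc Y$ is an isomorphism on cohomology relative to the diagonal. This gives a natural exact sequence
\[
H^*_G(Y^p)\oplus H^*(Y)\to H^*(Y\times BG)\xrightarrow{\ \delta\ }H^{*+1}(\Cyc Y)\to H^{*+1}_G(Y^p).
\]
In $H^*_G(Y^p)$ the class $\iota(y)$ becomes the transfer of $\mathrm{pr}_1^*y$ along a covering map. Such transfers commute with stable operations. Hence, for every stable operation $\Theta$,
\begin{equation}\label{commutator}
\Theta\iota(y)-\iota(\Theta y)\in\operatorname{im}\delta .
\end{equation}

\smallskip
\textit{Step 1. For $j\ge1$ and $c\in H^{2j+1}(Y)$ we have $P^j\iota(c)=\iota(P^jc)+\delta\xi$, where $\xi$ is a unit multiple of $c\otimes s\tau^{j(p-1)-1}$ plus terms of higher degree in $Y$.}

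Apply \eqref{commutator} to a large skeleton of $K(\FF_p,2j+1)$, and note that $\delta$ kills $H^*(BG)$. This gives the formula with some universal coefficient. To see that the coefficient is nonzero, it suffices to show that $P^j\iota(c)\ne0$ when $c$ is the generator for $Y=S^{2j+1}$.

Let $c'$ be the generator for $S^{2j}$. Under the natural map $S^1\times\Cyc S^{2j}\to\Cyc S^{2j+1}$, the class $P^j\iota(c)$ pulls back to the product of the generator of $H^1(S^1)$ with $\iota(c')^p$. Integrally, $\iota(c')^p$ pulls back to $p!\,c'^{\otimes p}$ on $(S^{2j})^p$. Its value on the fundamental class of $\Cyc S^{2j}$ is therefore $(p-1)!$, which is nonzero modulo $p$.

\smallskip
\textit{Step 2. If $Y$ has no $p$-torsion and $c\ne0$, then $\beta P^j\iota(c)\neq0$.}

The class $\iota(P^jc)$ lifts integrally, so $\beta P^j\iota(c)=\pm\delta\beta\xi$. The lowest component of $\beta\xi$ is a unit multiple of $c\otimes\tau^{j(p-1)}$, and its degree $2jp+1$ is less than $p(2j+1)$. By (S2) it is not in the kernel of $\delta$.

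\smallskip
\textit{Step 3. Induction on $k$.}

The case $k=0$ is trivial. Take $Y=Y_k$, which has no $p$-torsion by Lemma \ref{torsionfree}. Put $y=f_k^*\iota(x)$, $c=\Theta_ky$ and $j=ip^k$, and assume that $c\ne0$. By \eqref{commutator}, $\Theta_k\iota(y)=\iota(c)+\delta\xi'$ with $\deg\xi'=2j$. Since $\beta P^j\xi'=\beta(\xi'^p)=0$, Step 2 gives $\beta\Theta_{k+1}\iota(y)\ne0$.

On the other hand, a class on $\Cyc Y$ that vanishes on $\wY$ also vanishes on $Y$, because $H^*(Y)$ injects into $H^*(E)$. It is therefore a Mayer--Vietoris coboundary of a class on $E$. By Lemma \ref{exceptional}(a) it is killed by $\beta$. Hence $f_{k+1}^*\Theta_{k+1}\iota(x)=\rho^*\Theta_{k+1}\iota(y)$ is nonzero.
\end{proof}

\section{Weight homology of symmetric powers}\label{sec:weight}

Let $\kk$ be a perfect field of characteristic $p$, and let $\Gamma=\ZZ\times\Gamma'$ be a torsion-free abelian group. We denote the first coordinate of $\gamma\in\Gamma$ by $|\gamma|$, and the basis elements of the domain $\ZZ[\Gamma]$ by $u^\gamma$.

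\begin{definition}
A \emph{realization} is a contravariant additive symmetric monoidal functor $\omega$ from effective Chow motives with integer coefficients to finite-dimensional $\Gamma$-graded $\kk$-vector spaces, which sends the Lefschetz motive to a line of degree $(2,0)$. The sign rule on graded spaces is given by the parity of $|\gamma|$.
\end{definition}

A variety $V$ has a motive with compact support \cite{V1}, whose weight complex is a bounded complex of Chow motives up to homotopy \cite{GS,Bo}. The weight complex functor is exact and symmetric monoidal, also at the level of stable $\infty$-categories \cite{Ao}. Applying the dual of $\omega$ to the weight complex, with the same labels on graded pieces, we obtain the \emph{weight homology} $h(V)=\bigoplus_jh_j(V)$; see \cite[\S3]{GS} and \cite{KS}. We call $j$ the homological degree.

Weight homology is covariant for proper maps and satisfies the K\"unneth formula. For $Z\subset V$ closed there is a long exact sequence
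\[
\cdots\to h_j(Z)\to h_j(V)\to h_j(V\setminus Z)\to h_{j-1}(Z)\to\cdots
\]
preserving the $\Gamma$-grading. For smooth projective $Y$ one has $h(Y)=h_0(Y)=\omega(Y)^\vee$. Therefore
\[
\mu_\omega([V])=\sum_{j,\gamma}(-1)^{j+|\gamma|}\dim h_j(V)_\gamma\;u^\gamma\in\Frac\ZZ[\Gamma]
\]
is a motivic measure, and $\mu_\omega(\LL)=u^{(2,0)}$ is transcendental.

\begin{lemma}\label{leading}
Let $V$ be projective, and let $g:Z\to V$ range over the morphisms from smooth projective varieties. Then $h_0(V)$ is spanned by the images of the maps $g_*$.

Suppose moreover that $\omega=\gr H$ for an additive functor $H$ with values in filtered vector spaces. Let $c_g\in H(Z)$ be a family of classes, compatible with pullback and not all zero. Then there is a smallest step of the filtration containing every $c_g$. If $\bar c_g$ are the images in the corresponding graded piece, there is a nonzero linear form $\phi$ on $h_0(V)$ with $\phi\circ g_*=\bar c_g$ for all $g$.
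\end{lemma}

\begin{proof}
By \cite{GS}, $h_0(V)$ is the cokernel of $h(V_1)\to h(V_0)$ for a smooth projective hyperenvelope $V_\bullet\to V$. Every $g$ lifts to $V_0$ after composition with a birational morphism $q:Z'\to Z$ of smooth projective varieties, and $q_*q^*$ is the identity correspondence. So the required step is the smallest one containing the class on $V_0$. The leading term of that class defines $\phi$.
\end{proof}

Let $\ZZ(V)$ be the free abelian qfh-sheaf on a projective variety $V$. Its restriction to smooth varieties is the sheaf with transfers represented by $V$ \cite[\S6]{SV}. Hence morphisms between such sheaves act on weight homology, compatibly with products. If a finite group $H$ acts on $V$, then $\ZZ(V/H)$ is the sheaf of coinvariants of $\ZZ(V)$; compare \cite[\S2.2]{V2}. The usual transfer for coinvariants shows that
\begin{equation}\label{transfer}
h(V/H')\to h(V/H)\ \text{ is surjective if $H'\subset H$ has index prime to $p$.}
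\end{equation}

For any variety $V$, addition of zero-cycles makes
\[
A(V)=\bigoplus_{n\ge0}h(\Sym^nV)
\]
a supercommutative algebra, in which $h_j(\Sym^nV)_\gamma$ has parity $j+|\gamma|$. Let $Q_n(V)$ be the quotient of $h(\Sym^nV)$ by the decomposable elements. If $V$ is projective, then $\bigoplus_n\ZZ(\Sym^nV)$ is the symmetric algebra of $\ZZ(V)$. In that case $A(V)$ is a connected Hopf algebra.

\begin{proposition}\label{product}
Let $V$ be projective. Then $Q_n(V)=0$ unless $n$ is a power of $p$, and
\begin{equation}\label{eq:product}
Z_{\mu_\omega}(V,t)=\prod_{k\ge0}\prod_{\gamma}\bigl(1-u^\gamma t^{p^k}\bigr)^{-m_{k,\gamma}}
\end{equation}
for integers $m_{k,\gamma}$, of which finitely many are nonzero for each $k$. Moreover:
\begin{itemize}
\item[(a)] If $p\nmid|\gamma|$, then $m_{k,\gamma}$ is the superdimension of $Q_{p^k}(V)_\gamma$.
\item[(b)] If $Z_{\mu_\omega}(V,t)$ is rational, then $m_{k,\gamma}=0$ for all large $k$ and all $\gamma$.
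\end{itemize}
\end{proposition}

\begin{proof}
If $n$ is not a power of $p$, then some $\binom nj$ with $0<j<n$ is prime to $p$, so $Q_n(V)=0$ by \eqref{transfer}. By Borel's theorem \cite[Theorem 7.11]{MM}, whose proof respects additional gradings, $A(V)$ is a tensor product of algebras with one homogeneous generator. Each factor is exterior on an odd generator, or polynomial on an even generator, possibly truncated at a power of $p$. Taking superdimensions gives \eqref{eq:product}. A truncation contributes only to degrees $\gamma\in p\Gamma$, which proves (a).

For (b), write $t\frac{d}{dt}\log Z_{\mu_\omega}(V,t)=\sum\psi_nt^n$. Fix $k$ and put $\psi_{p^k}=\sum_\gamma n_\gamma u^\gamma$. By \eqref{eq:product},
\[
\psi_{p^kl}=\sum_\gamma n_\gamma u^{l\gamma}\quad(p\nmid l),\qquad
\psi_{p^{k+1}}=\sum_\gamma n_\gamma u^{p\gamma}+p^{k+1}\sum_\gamma m_{k+1,\gamma}u^\gamma .
\]
If the series is rational, then $\psi_n=\sum_j\pm\alpha_j^n$ for finitely many nonzero $\alpha_j$ in an algebraic closure of $\Frac\ZZ[\Gamma]$. For large $k$, the multiplicative group generated by the $u^\gamma$ and the $\alpha_j^{p^k}$ has no $p$-torsion, because neither $\Gamma$ nor the quotient by $\Gamma$ has any. Distinct elements of this group then have distinct $p$-th powers. The identity
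\[
\sum_j\pm(\alpha_j^{p^k})^l=\sum_\gamma n_\gamma(u^\gamma)^l
\]
holds for all positive $l\equiv1\pmod p$. By the Vandermonde determinant, the two sides agree term by term once equal bases are collected. So the identity also holds for $l=p$, and all $m_{k+1,\gamma}$ vanish.
\end{proof}

In degrees prime to $p$, the indecomposables satisfy excision.

\begin{lemma}\label{excision}
Let $V$ be projective and $Z\subset V$ closed. If $p\nmid|\gamma|$ and $Q_n(Z)_\gamma=0$, then there is an isomorphism $Q_n(V)_\gamma\cong Q_n(V\setminus Z)_\gamma$ preserving the homological degree.
\end{lemma}

\begin{proof}
We use the classical Dynkin operator. In a connected supercommutative Hopf algebra with an additional $\Gamma$-grading, let $D$ be the convolution of the antipode with the derivation that multiplies degree $\gamma$ by $|\gamma|$. Then $D(xy)=D(x)\varepsilon(y)+\varepsilon(x)D(y)$, where $\varepsilon$ is the counit. So $D$ kills the decomposables, and modulo decomposables it is multiplication by $|\gamma|$. Thus $D/|\gamma|$ is a projector in degree $\gamma$, and its image maps isomorphically onto the indecomposables.

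Filter $\Sym^nV$ by the closed sets of cycles having at most $j$ points outside $Z$. The corresponding filtration on the symmetric algebra of $\ZZ(V)$ is respected by the product, the coproduct and the antipode. Applying the weight complex and $\omega^\vee$, we obtain a spectral sequence of Hopf algebras converging to $A(V)$. As an algebra, its first page is $A(Z)\otimes A(V\setminus Z)$.

The operator $D$ acts on this spectral sequence. In degree $(n,\gamma)$ its image is a direct summand, which starts from $Q_n(Z)_\gamma\oplus Q_n(V\setminus Z)_\gamma$ and converges to $Q_n(V)_\gamma$. The first term vanishes and the second lies in the single filtration degree $n$. So there are no differentials.
\end{proof}

\section{Irrationality theorem}\label{sec:main}

\subsection{The prime $p$}
Let $X$ be as in Theorem \ref{main}, with $d=\dim X$ and $\ell=\ell(X)$. Fix $(a,b)$ with $a-b=\ell$ and $h^{a,b}(X)\ne0$. Choose a finitely generated subring of $\CC$ over which $X$ has a smooth projective model with free Hodge and de Rham cohomology. Enlarge it so that it contains the matrix entries of the Hodge projectors in a basis of $H^*(X,\ZZ)/\text{torsion}$.

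By \cite{Ca}, this ring embeds in $\ZZ_p$ for infinitely many $p$. We fix such a prime with $p>2d$ for which $H^*(X,\ZZ)$ has no $p$-torsion, and we extend the embedding to an isomorphism $\CC\cong\CC_p$. Let $\cO\subset\CC$ be the resulting valuation ring, $\fm$ its maximal ideal, and $\cX$ the resulting model of $X$ over $\cO$.

Until \S\ref{sec:even} we assume that $\ell$ is odd. We write $a+b=2i+1$, so that
\begin{equation}\label{gap}
i\ge b+1 .
\end{equation}

\subsection{A vanishing theorem}
We extend Steenrod powers to coefficients in an $\FF_p$-algebra by the rule $P^j(y\otimes r)=P^j(y)\otimes r^p$.

\begin{proposition}\label{vanishing}
There are a finite field $\kk\supset\FF_p$ and a nonzero class $x\in H^{2i+1}(X,\kk)$ such that the classes $c_k=\Theta_k\iota(x)$ on $\Sym^{p^k}X$ have the following property. Let $Z$ be smooth, connected and projective, and let $g_j:Z\to\Sym^{p^{k_j}}X$ be finitely many morphisms. Then
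\[
\prod_jg_j^*c_{k_j}=0\qquad\text{whenever}\qquad 2\dim Z<\sum_j\bigl(\deg c_{k_j}+p^{k_j}\bigr).
\]
\end{proposition}

\begin{proof}
Let $R=\cO^\flat$ be the tilt of $\cO$, and let $\Ainf=W(R)$ with its Frobenius $\varphi$. Let $\varpi=[\epsilon]-1$ be the element called $\mu$ in \cite{BMS}, and put $\tilde\xi=\varphi(\varpi)/\varpi$. Normalize the valuation $v$ of $R$ by $v(\varpi)=1$.

\smallskip
\textit{Step 1. Choice of $x$.}

Let $T=H^{2i+1}(X,\ZZ_p)$, and let $\fM$ be the $\Ainf$-cohomology of $\cX$ in the same degree. The crystalline cohomology of the special fiber is torsion-free, so \cite[Theorems 1.7, 1.8, 4.28, 14.5]{BMS} give the following. The $\Ainf$-module $\fM$ is free and $\fM[1/\varpi]=T\otimes\Ainf[1/\varpi]$. The operator $1\otimes\varphi$ preserves $\fM$, and under $\Ainf\to W(\overline\FF_p)$ it specializes to the crystalline Frobenius. Under Fargues' equivalence, $\fM$ corresponds to $T$ with the lattice $H^{2i+1}_{\mathrm{dR}}\otimes B^+_{\mathrm{dR}}$.

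The jumps of the Hodge filtration lie in $[b,a]$, so full faithfulness of that equivalence gives
\[
\varpi^a\,T\otimes\Ainf\subset\fM\subset\varpi^b\,T\otimes\Ainf .
\]
In a basis of $T$, write a basis of $\fM$ as the columns of a matrix $\varpi^bB$. Then $B$ and $\varpi^\ell B^{-1}$ have entries in $\Ainf$, and the matrix of Frobenius on $\fM$ is $\tilde\xi^{\,b}B^{-1}\varphi(B)$. Hence $B^{-1}\varphi(B)$ has entries in $\Ainf[1/\tilde\xi]\cap\Ainf[1/\varpi]$. This intersection is $\Ainf$, since $\varpi$ is not a zero divisor modulo $\tilde\xi$.

By Mazur's theorem \cite{Ma}, the elementary divisors of the crystalline Frobenius are the $p^j$ with multiplicities $h^{j,2i+1-j}$. In particular it is not divisible by $p^{b+1}$. As $\tilde\xi$ specializes to $p$, some entry of $B^{-1}\varphi(B)$ is a unit. Reducing modulo $p$, we see that some entry of $B$ has valuation at most $\ell/p\le1/2$.

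Consequently there are $\tilde x\in H^{2i+1}(X,\FF_p)\otimes R$ and $r\in R$ such that
\[
r\tilde x\in\fM/p,\qquad v(r)\le b+\tfrac12,
\]
and the reduction $x$ of $\tilde x$ modulo the maximal ideal of $R$ is nonzero. The residue field of $R$ is $\overline\FF_p$, so $x$ is defined over a finite field $\kk$.

\smallskip
\textit{Step 2. A subalgebra of the cohomology of $Z$.}

Let $\cZ$ be any flat projective $\cO$-scheme, with special fiber $\cZ_s$ over $\overline\FF_p$. Let $\nu$ be the specialization map from the \'etale site of its adic generic fiber to the \'etale site of $\cZ_s$, and put
\[
K_\cZ=R\varprojlim\nolimits_\varphi R\nu_*(\cO^+/p).
\]
This is a sheaf of $E_\infty$-$R$-algebras. Recall from \cite[\S6]{BMS} that $L\eta_\varpi K_\cZ$ is computed from any torsion-free representative $K^\bullet$ as the complex with terms
\[
(\eta K)^q=\{z\in\varpi^qK^q: dz\in\varpi^{q+1}K^{q+1}\}.
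\]
This construction is lax symmetric monoidal and commutes with inverse images.

Suppose that the generic fiber $Z$ is smooth. By the primitive comparison theorem \cite[Theorem 5.1]{Sc}, the map $H^n(Z,\FF_p)\otimes R\to H^n(\cZ_s,K_\cZ)$ has kernel and cokernel killed by the maximal ideal of $R$. So we may define
\[
L^n(\cZ)=\operatorname{im}\bigl(H^n(\cZ_s,L\eta_\varpi K_\cZ)\to H^n(Z,\FF_p)\otimes R[1/\varpi]\bigr).
\]
This arrow comes from a map of $E_\infty$-algebras. Hence $L^*(\cZ)$ is closed under cup products and Steenrod powers. We claim that
\begin{equation}\label{divisible}
L^n(\cZ)\subset\varpi^{\,n-\dim Z}\,H^n(Z,\FF_p)\otimes R .
\end{equation}

Take $K^\bullet$ bounded below and put $q=n-\dim Z$. The quotient of $\eta K$ by the subcomplex $\eta K\cap\varpi^qK$ lies in degrees less than $q$. The $p$-cohomological dimension of $\cZ_s$ is at most $\dim Z$ \cite[X, 5.2]{SGA4}, so this quotient has no hypercohomology in degree $n$. Every class in $L^n(\cZ)$ therefore comes from $H^n(\cZ_s,\varpi^qK)$. The image of $H^n(\cZ_s,K)$ is almost contained in the lattice $H^n(Z,\FF_p)\otimes R$, hence contained in it. This proves \eqref{divisible}.

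\smallskip
\textit{Step 3. If $g:\cZ\to\Sym^n\cX$ is a morphism, then $g^*\iota(r\tilde x)\in L^*(\cZ)$.}

By definition, $\Ainf$-cohomology is the hypercohomology of $L\eta_\varpi R\nu_*\AA_{\mathrm{inf}}$. Reduction modulo $p$ maps it to the hypercohomology of $L\eta_\varpi K_\cX$. Thus $r\tilde x\in L^*(\cX)$.

Let $\pi:\cZ'\to\cZ$ be the flat part of the base change of $\cX\times\Sym^{n-1}\cX\to\Sym^n\cX$. It is a finite morphism. On generic fibers we have $\pi_*(\cO^+/p)=\pi_*\FF_p\otimes\cO^+/p$, as one checks on geometric stalks. So the trace $\pi_*\FF_p\to\FF_p$ induces a map $\pi_*K_{\cZ'}\to K_\cZ$. On special fibers $\pi_*$ is exact and therefore commutes with $L\eta_\varpi$. We obtain a map $\pi_*L\eta_\varpi K_{\cZ'}\to L\eta_\varpi K_\cZ$ compatible with the trace on cohomology with coefficients in $\FF_p$. Pulling back along $\cZ'\to\cX$ and applying this map proves the assertion.

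\smallskip
\textit{Step 4. Conclusion.}

Embed $Z$ in a projective space $\PP^N$, and let $\cZ$ be its closure in $\PP^N_\cO\times\prod_j\Sym^{p^{k_j}}\cX$. Put $e=\sum p^{k_j}$ and $n=\sum\deg c_{k_j}$. The class
\[
\tilde c=\prod_jg_j^*\Theta_{k_j}\iota(\tilde x)\in H^n(Z,\FF_p)\otimes R
\]
reduces to the product in the statement. By Steps 2 and 3, $r^e\tilde c\in L^n(\cZ)$. By \eqref{gap} we have $n\ge(2b+2)e$. If $2\dim Z<n+e$, then
\[
v(r^e)\le(b+\tfrac12)e\le\tfrac12(n-e)<n-\dim Z .
\]
So \eqref{divisible} shows that $\tilde c$ reduces to zero.
\end{proof}

\subsection{A motivic measure}
We do not know a K\"unneth formula for the algebras $L^*(\cZ)$, so they do not directly give a measure. We obtain one from the Hilbert--Mumford criterion instead.

\begin{proposition}\label{filtration}
One can equip the groups $H^n(Y,\kk)$, for all smooth connected projective $Y$, with increasing filtrations $(F_\lambda)_{\lambda\in\RR}$ so that:
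\begin{itemize}
\item[(a)] algebraic correspondences preserve the filtrations, and the K\"unneth isomorphism is an isomorphism of filtered spaces;
\item[(b)] the jumps of the filtration on $H^*(Y,\kk)$ lie in $[-2\dim Y,2\dim Y]$;
\item[(c)] $g^*c_k\in F_{-p^k}$ for every morphism $g:Y\to\Sym^{p^k}X$.
\end{itemize}
\end{proposition}

\begin{proof}
Filtrations on the spaces $H^n(Y,\kk)$ induce filtrations on their duals and on tensor products. We attach integer \emph{labels} to three kinds of tensors, and we require that each tensor lie in the step of the filtration indexed by its label.
\begin{itemize}
\item[(1)] A K\"unneth component of the class of a subvariety of a product $Z_1\times\dots\times Z_m$ of smooth projective varieties has label $0$. Here each factor $H^n(Z_j)$ may also be regarded as $H^{2\dim Z_j-n}(Z_j)^\vee$, and we include every such choice.
\item[(2)] Every element of $H^n(Y,\kk)$ or of its dual has label $2\dim Y$.
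\item[(3)] Every class $g^*c_k$ has label $-p^k$.
\end{itemize}
These requirements imply (a), (b) and (c). For (a), note that the K\"unneth isomorphism and its inverse are both given by the diagonal of the product.

\smallskip
\textit{Step 1. A complete contraction of labelled tensors vanishes if the sum of the labels is negative.}

A contraction is described by a graph, with a tensor at each vertex and a variety $Z_e$ on each edge $e$. First allow only whole cycle classes at the vertices of type (1), and contract over all of $H^*(Z_e)$. The result is a sum of integrals $\int_Zc\,y$ over resolutions $Z$ of subvarieties of $\prod Z_e$. Here $c$ is a product of classes of type (3), and $\deg y$ is at most the sum of the labels of type (2). Such an integral can be nonzero only if $2\dim Z=\deg c+\deg y$, and in that case $c=0$ by Proposition \ref{vanishing}.

K\"unneth components are not known to be algebraic, so they need a further argument. For $z\in\overline\kk^\times$ let $z^{\deg}$ be the operator acting by $z^n$ on $H^n$. The K\"unneth projectors are linear combinations of these operators. It therefore suffices to prove the vanishing when an operator $z_e^{\deg}$ is inserted on each edge. We use induction on the number of distinct values $z_e\neq1$.

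Cut all the edges carrying one such value $z$. This gives a homogeneous endomorphism $f$ of the cohomology of the product of the corresponding varieties, and the contraction is, up to sign, the supertrace of $f\circ z^{\deg}$. A matrix entry of $f^N$ is a contraction of $N$ copies of our tensors with a bounded number of tensors of type (2), and it does not involve the value $z$. For large $N$ its total label is negative, so it vanishes by induction. Thus $f$ is nilpotent. Since $f$ is homogeneous, $f\circ z^{\deg}$ is nilpotent too, and its supertrace is zero.

\smallskip
Now fix finitely many labelled tensors $T_j\in W_j$ with labels $\lambda_j$, where each $W_j$ is a tensor product of spaces $H^n(Y,\kk)$ and their duals. Let $\mathbf G$ be the product of the groups $\GL(H^n(Y,\kk))$ that are involved, and put $T=(T_j)\in W=\bigoplus W_j$.

\smallskip
\textit{Step 2. If $\Phi$ is a $\mathbf G$-invariant polynomial on $W$ of multidegree $(m_j)$, and $\sum m_j\lambda_j<0$, then $\Phi(T)=0$.}

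In characteristic $p$ an invariant polynomial need not be a combination of contractions. Following Haboush \cite{Ha}, we use Steinberg modules. Let $M'=\bigotimes W_j^{\otimes m_j}$, and let $M\subset M'$ be the submodule of tensors fixed by $\prod S_{m_j}$. Then $\Phi$ is an invariant linear form on $M$, and its value on $T'=\bigotimes T_j^{\otimes m_j}$ is $\Phi(T)$.

Let $\St$ be the simple $\mathbf G$-module with highest weight $(p^N-1)(r-1,\dots,1,0)$ on each factor $\GL_r$. It is both a Weyl module and an induced module. For large $N$, the module $(M'/M)^\vee\otimes\St$ has a good filtration, by the tensor identity and Kempf's vanishing theorem. Hence $\Ext^1_{\mathbf G}((M'/M)\otimes\St,\St)=0$ \cite[II.3.18, II.4.13]{Jan}. So $\Phi\otimes\mathrm{id}$ extends to an equivariant map $M'\otimes\St\to\St$.

The module $\St$ is a direct summand of a tensor product $W_0$ of standard modules. Indeed, its highest weights are $p$-regular partitions, so the natural forms on the corresponding Specht modules are nonzero \cite[Theorem 11.1]{Jam}. This says that some composite $\St\to W_0\to\St$ is nonzero.

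We obtain an equivariant map $M'\otimes W_0\to W_0$ under which $T'$ acts as $\Phi(T)$ times a nonzero idempotent. Equivariant maps between mixed tensor powers of standard modules are linear combinations of contractions and permutations, in every characteristic \cite{DP}. Step 1, applied to the matrix entries of high powers, shows that $T'$ acts nilpotently. Therefore $\Phi(T)=0$.

\smallskip
\textit{Step 3. Construction of the filtrations.}

Let $\mathbb G_m$ act on $W_j$ with weight $\lambda_j$ and on $\AA^1$ with weight $1$. By Step 2, every $(\mathbf G\times\mathbb G_m)$-invariant function on $W\times\AA^1$ that vanishes on $W\times\{0\}$ also vanishes at $(T,1)$. Invariants of a reductive group separate disjoint closed invariant subsets \cite{Ha}. So the orbit closure of $(T,1)$ meets $W\times\{0\}$.

Since $\kk$ is perfect, Kempf's theorem \cite[Corollary 4.3]{Ke} gives a cocharacter $z\mapsto(\chi(z)^{-1},z^m)$, defined over $\kk$, along which $(T,1)$ has a limit in $W\times\{0\}$. Then $m>0$, and all $\chi$-weights occurring in $T_j$ are at most $m\lambda_j$. Let $F_\lambda$ be the sum of the weight spaces of $\chi$ of weight at most $m\lambda$. These filtrations meet the chosen finite set of requirements.

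Finally, $\kk$ is finite, so the filtrations on $H^n(Y,\kk)$ satisfying (b) form a compact space, the union of one cube for each basis. Each requirement is a closed condition, since on a product of cubes it is a system of non-strict linear inequalities. Any finite set of requirements can be met together with the finitely many requirements of type (2) for the varieties involved. Tychonoff's theorem finishes the proof.
\end{proof}

\subsection{Odd level}
By Proposition \ref{filtration}(a), $\omega=\gr^FH^*(-,\kk)$ is a realization with $\Gamma=\ZZ\times\RR$. By part (b), resolution of singularities and the long exact sequence, $h(W\times\AA^j)_{(m,\lambda)}=0$ whenever $|\lambda|>2\dim W$. The following lemma rules out cancellation in the exponents that concern us.

\begin{lemma}\label{pure}
Let $Y$ be smooth, connected and projective of positive dimension. Let $\gamma=(m,\lambda)$ with $p\nmid m$ and $|\lambda|>2p^{k-1}\dim Y$. Then $Q_{p^k}(Y)_\gamma$ is concentrated in homological degree $0$.
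\end{lemma}

\begin{proof}
This is clear for $k=0$. Let $k\ge1$ and $n=p^{k-1}$. By the bound above and Lemma \ref{exceptional}(b), both $Q_n(Y)_\gamma$ and $Q_n(E)_\gamma$ vanish. Lemma \ref{excision} gives
\[
Q_n(\Cyc Y)_\gamma\cong Q_n(U)_\gamma\cong Q_n(\wY)_\gamma .
\]
Since $\dim\wY=p\dim Y$, the last space is concentrated in degree $0$ by induction. The subgroup $G\wr S_n\subset S_{pn}$ has index prime to $p$, so $Q_n(\Cyc Y)\to Q_{pn}(Y)$ is surjective by \eqref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for odd $\ell$]
Fix $k\ge1$. The classes $g^*c_k$ are not all zero, by Proposition \ref{nonzero} and extension of scalars. By Lemma \ref{leading} and Proposition \ref{filtration}(c), their leading terms define a nonzero linear form $\phi$ on $h_0(\Sym^{p^k}X)_\gamma$, where
\[
\gamma=(2ip^k+1,\lambda),\qquad\lambda\le-p^k .
\]

The algebra $A(X)$ is generated in degrees that are powers of $p$. So the decomposables are spanned by the images of products of varieties $\Sym^{p^j}X$ with $j<k$. The pullback of $c_k$ to such a product is a sum of classes coming from the factors. These classes vanish, because $2ip^k+1>2p^jd$. Hence $\phi$ kills the decomposables, and $Q_{p^k}(X)_\gamma\ne0$.

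Since $p>2d$, Lemma \ref{pure} shows that this space is concentrated in homological degree $0$. Thus $m_{k,\gamma}\ne0$ by Proposition \ref{product}(a). This holds for every $k\ge1$, so $Z_{\mu_\omega}(X,t)$ is not rational by Proposition \ref{product}(b).
\end{proof}

\subsection{Even level}\label{sec:even}
Now let $\ell$ be even. For a smooth projective $Y$, call a class in $H^*(Y,\CC)$ \emph{integral} if it lies in the $\cO$-span of $H^*(Y,\ZZ)$. Let $L_+\subset H^{A,B}(Y)$ consist of the $(A,B)$-components of those integral classes of degree $A+B$ whose Hodge components all have first index at least $A$. Define $L_-$ in the same way, with ``at most $A$''.

Both are $\cO$-lattices in $H^{A,B}(Y)$. They are preserved by correspondences and compatible with the K\"unneth formula, since a filtration of a finite free $\cO$-module by saturated submodules splits. There is a basis $e_j$ of $L_+$ such that the vectors $p^{-\lambda_j}e_j$ form a basis of $L_-$, for some $\lambda_j\in\QQ$. Give $L_+/\fm L_+$ the decreasing filtration by the images of $L_+\cap p^\lambda L_-$. The associated graded spaces, placed in degrees $(A+B,A-B,\lambda)$, form a realization $\omega$ over $\overline\FF_p$.

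We call $A-B$ the \emph{level} of such a degree, and the pair $(A-B,\lambda)$ its \emph{size}. Sizes are ordered lexicographically. By the choice of $p$ we have $L_+=L_-$ on $X$, so $h(X)$ has sizes at most $(\ell,0)$.

\begin{lemma}\label{size}
Let $Y$ be smooth, connected and projective. Suppose that $h(Y)$ has sizes at most $(l,e)$ and that $0<\dim Y<pl$. Then $h(\Sym^nY)$ has sizes at most $(nl,\,ne+v_p(n!))$, and its part of level $nl$ lies in homological degree $0$. If $n=pm$, then $h(\Sym^m\wY)$ surjects onto this part.
\end{lemma}

\begin{proof}
By Lemma \ref{exceptional}(a), the Hodge structure $H^*(\wY,\QQ)$ differs from $H^*(Y^p,\QQ)^G$ by subquotients of Tate twists of $H^*(Y,\QQ)$. So its levels are at most $pl$, and every class of level $pl$ is pulled back from $\Cyc Y$. On such classes, the graph of $Y^p\dashrightarrow\wY$ and its transpose compose to multiplication by $p$. Hence $p^{pe+1}L_-\subset L_+$ in that level. Thus $\wY$ satisfies the hypotheses with $(pl,pe+1)$ in place of $(l,e)$.

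We now argue by induction on $n$, for all $Y$ at once. If $p\nmid n$, then $h(\Sym^nY)$ is a quotient of $h(Y)\otimes h(\Sym^{n-1}Y)$ by \eqref{transfer}, and we are done.

Let $n=pm$ and $q\le m$. The complement of $\Sym^qU$ in $\Sym^q\wY$ is stratified by the varieties $\Sym^{q-j}U\times\Sym^jE$ with $j>0$. The same holds in $\Sym^q\Cyc Y$, with $Y$ in place of $E$. By Lemma \ref{exceptional}(b), the second factors have levels at most $j\dim Y<jpl$. By induction on $q$, the space $h(\Sym^qU)$ has levels at most $qpl$, and the maps
\[
h(\Sym^q\wY)\to h(\Sym^q\Cyc Y)\to h(\Sym^qU)
\]
are isomorphisms in levels at least $qpl$. Finally, $h(\Sym^m\Cyc Y)$ surjects onto $h(\Sym^nY)$ by \eqref{transfer}, and $m(pe+1)+v_p(m!)=ne+v_p(n!)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for even $\ell$]
By the choice of $p$ and Poincar\'e duality, there are integral classes $\sigma\in H^{a,b}(X)$ and $\sigma'\in H^{d-a,d-b}(X)$ with $\int_X\sigma\sigma'=1$. For $n=p^k$, let $\sigma_k,\sigma_k'\in H^*(\Sym^nX,\CC)$ be the classes that pull back to $\sigma^{\otimes n}$ and $\sigma'^{\otimes n}$. The class $n!\,\sigma_k$ is integral, being the trace of $\sigma^{\otimes n}$. Note that $\pm n\ell$ are the extreme levels on $Y_k$.

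We claim that $f_k^*\sigma_k$ is a Hodge component of a homogeneous integral class $\theta_k$. Take $\theta_0=\sigma$. Given $\theta_k$, use Lemma \ref{torsionfree}(a) for $Y=Y_k$ to extend $P(\theta_k)|_U$ to an integral class $\theta_{k+1}$. The difference $\theta_{k+1}-\rho^*(\theta_k^{\otimes p})$ comes from $H_*(E,\CC)$, so it has no component of extreme level. This proves the claim. In the same way, $f_k^*\sigma'_k$ is a Hodge component of an integral class $\theta'_k$.

It follows that $n!\,f_k^*\sigma_k$ lies in $L_+\cap p^{v_p(n!)}L_-$. In this bidegree $L_+$ consists of integral classes, and
\[
\int_{Y_k}n!\,f_k^*\sigma_k\cdot\theta_k'=\deg f_k
\]
is a unit of $\cO$. So $n!\,f_k^*\sigma_k\notin\fm L_+$.

Apply Lemma \ref{leading} to the reductions of the classes $n!\,g^*\sigma_k$. We get a nonzero form on $h_0(\Sym^nX)_\gamma$, for a degree $\gamma$ of size $(n\ell,\lambda)$. By Lemma \ref{size}, $h(Y_k)$ surjects onto this space. Hence the form is nonzero on $h(Y_k)$, and $\lambda\ge v_p(n!)$. Lemma \ref{size} then shows that $\lambda=v_p(n!)$ and that $u^\gamma t^n$ has nonzero coefficient in $Z_{\mu_\omega}(X,t)$.

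By Lemma \ref{size} and induction on $j$, every $\gamma'$ with $m_{j,\gamma'}\ne0$ has size at most $(p^j\ell,v_p(p^j!))$. If $p^k=\sum n_q$ is a partition with at least two parts, then $\sum v_p(n_q!)<v_p(p^k!)$. So the factors of \eqref{eq:product} with $j<k$ do not contribute to the coefficient of $u^\gamma t^n$. Therefore $m_{k,\gamma}\ne0$ for every $k$, and Proposition \ref{product}(b) applies.
\end{proof}

\section{Some applications}\label{sec:app}

We first observe that the irrationality persists in the ring used for motivic integration.

\begin{proposition}
If $\ell(X)\ge2$, then $Z(X,t)$ is not rational over the completion of $K_0(\cV_\CC)[\LL^{-1}]$ with respect to the dimension filtration.
\end{proposition}

\begin{proof}
For both realizations of Section \ref{sec:main}, $\mu_\omega([V])$ has degree at most $2\dim V$ in the variable $u_1=u^{(1,0)}$, and $\mu_\omega(\LL)=u_1^2$. So $\mu_\omega$ extends to the completion, with values in the field $(\Frac\ZZ[\Gamma'])((u_1^{-1}))$. A power series that is irrational over a field stays irrational over any field extension.
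\end{proof}

Next we treat hypersurfaces. No genericity assumption is needed.

\begin{proposition}
Let $X\subset\PP^{d+1}$ be a smooth hypersurface of degree $e$ and dimension $d\ge2$, with $(d,e)\notin\{(3,3),(3,4),(5,3)\}$. The following are equivalent:
\begin{itemize}
\item[(a)] $Z(X,t)$ is rational over $K_0(\cV_\CC)$;
\item[(b)] $Z_\mu(X,t)$ is rational for every field-valued measure with $\mu(\LL)\ne0$;
\item[(c)] $X$ is a hyperplane, a quadric or a cubic surface.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly (a) implies (b). In case (c) we have $[X]=\sum n_j\LL^j$, so $Z(X,t)=\prod(1-\LL^jt)^{-n_j}$ and (a) holds.

Let $e\ge3$. By Griffiths' description of primitive cohomology in terms of the Jacobian ring, $h^{d-q,q}_{\mathrm{prim}}(X)\neq0$ exactly when $0\le(q+1)e-d-2\le(d+2)(e-2)$. Hence
\[
\ell(X)=d-2\lfloor(d+1)/e\rfloor .
\]
This is at most $1$ only for $(d,e)=(2,3),(3,3),(3,4),(5,3)$. So (b) implies (c) by Theorem \ref{main}.
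\end{proof}

The three excluded families have level one, and our method gives no information about them.

\begin{question}
Which smooth cubic threefolds, quartic threefolds and cubic fivefolds have a pointwise rational zeta function?
\end{question}

\end{document}
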